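\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cau}{\mathcal{C}}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Cauchy transform and projections]
{Boundedness of the Cauchy transform and analytic capacity for measures
with logarithmically integrable projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The remaining half of Vitushkin's conjecture asks whether a compact plane set
of positive Favard length has positive analytic capacity. Favard length can be
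written as an integral of arithmetic means over the directions. We prove that
analytic capacity dominates the corresponding integral of geometric means, for
all compact sets. Consequently a set is non-removable for bounded analytic
functions if it carries a non-zero measure whose projections lie in $L\log L$
on average over an interval of directions. The theorem of Chang and Tolsa
required $L^2$. If the projections are merely non-singular for a set of
directions of positive measure, we show that the capacity of the
$\delta$-neighbourhood of the set cannot decay like any power of
$\log(1/\delta)$.
\end{abstract}

\maketitle

\section{Introduction}

For a finite Borel measure $\mu$ in $\C$ and $f\in L^1(\mu)$, put
\begin{equation*}
\Cau_\mu^\varepsilon f(z)=\int_{|z-w|>\varepsilon}\frac{f(w)}{z-w}\,d\mu w,
\qquad
\|\Cau_\mu\|=\sup_{\varepsilon>0}\|\Cau_\mu^\varepsilon\|_{L^2(\mu)\to L^2(\mu)}.
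\end{equation*}
The analytic capacity $\gamma(E)$ of a compact set $E$ is the supremum of
$|F'(\infty)|$ over the analytic functions $F$ in $\C\setminus E$ with
$|F|\leq1$. It vanishes exactly when $E$ is removable for bounded analytic
functions. For $\theta\in\T=\R/\pi\mathbb{Z}$, represented in $[0,\pi)$, let
$P_\theta z=\operatorname{Re}(e^{-i\theta}z)$, and let $P_\theta\mu$ be the
image of $\mu$ under $P_\theta$. The Favard length of $E$ is
\begin{equation*}
\Fav(E)=\int_\T|P_\theta E|\,d\theta,
\end{equation*}
where $|\cdot|$ is Lebesgue measure.

Chousionis and Mattila \cite{CM} used $L^2$ estimates across Lipschitz graphs
to show that the truncations $\Cau^\varepsilon_\mu$ converge weakly on dense
subspaces of $L^2(\mu)$ for every measure of linear growth. Weak convergence on
the whole space amounts to $\|\Cau_\mu\|<\infty$, see \cite{MV}. A Lipschitz
graph is a set which projects well in an interval of directions, and an old
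problem is to decide how little information on projections suffices to produce
a measure with $\|\Cau_\mu\|<\infty$.

Vitushkin conjectured that $\gamma(E)>0$ if and only if $\Fav(E)>0$. This is
true for sets of finite length, by the theorems of Besicovitch, Calder\'on and
David, see \cite{Tb}. Mattila \cite{M} showed that it is false in general, and
Jones and Murai \cite{JM} found a set with $\gamma(E)>0=\Fav(E)$. To our
knowledge the implication
\begin{equation}\label{vit}
\Fav(E)>0\ \Longrightarrow\ \gamma(E)>0
\end{equation}
is open. D\k{a}browski and Villa \cite{DV} and D\k{a}browski \cite{D} proved it
for sets which have large projections at all locations and scales. For
arbitrary compact sets the closest earlier result is due to Chang and Tolsa
\cite{CT}: if $\mu$ is a probability measure on $E$ and $I\subset\T$ is an
interval, then
\begin{equation}\label{ct}
\gamma(E)\geq c_I\Big(\int_I\|P_\theta\mu\|_2^2\,d\theta\Big)^{-1}.
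\end{equation}
Their proof interprets the integral as a conical energy of pairs of points, so
the exponent $2$ is built into it. By a different method we shall lower the
integrability to $L\log L$, and further to a pointwise logarithmic condition.
We do not prove \eqref{vit} itself. Remark \ref{gap} describes exactly what is
missing.

Two definitions are needed.

\begin{df}
The class $\mathcal{G}$ consists of the closed sets $G\subset\T$ with $|G|>0$
and
\begin{equation*}
\kappa(G)=\int_{\T\setminus G}\log\frac{\pi}{\dist(\theta,G)}\,d\theta<\infty.
\end{equation*}
\end{df}

These are the Beurling--Carleson sets of positive measure. They include $\T$,
the closed intervals, and many nowhere dense sets. In Section 2 we attach to
each $G\in\mathcal{G}$ a probability measure $\omega_G$ on $G$ such that
$\omega_\T=d\theta/\pi$ and, with an absolute constant $C_0$,
\begin{equation}\label{om}
\frac{1}{C_0|G|}\leq\frac{d\omega_G}{d\theta}\leq\frac{C_0}{|G|}\quad\text{on }G.
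\end{equation}

\begin{df}
Let $\mu$ be a finite Borel measure with compact support and let
$G\in\mathcal{G}$. A Borel function $g:\C\times G\to[0,\infty)$ is
\emph{admissible} for $\mu$ if for almost every $\theta\in G$,
\begin{equation*}
\int_{P_\theta^{-1}S}g(z,\theta)\,d\mu z\leq|S|
\quad\text{for all Borel sets }S\subset\R.
\end{equation*}
Its \emph{geometric mean} is
\begin{equation*}
m_g(z)=\exp\int_G\log g(z,\theta)\,d\omega_G\theta .
\end{equation*}
\end{df}

Since $\iint g\,d\mu\,d\omega_G\leq\diam(\spt\mu)$, the number
$m_g(z)\in[0,\infty)$ is well defined for $\mu$ almost all $z$. Here is the
main theorem. It assumes no regularity of $\mu$ or of its support.

\begin{thm}\label{main}
Let $G\in\mathcal{G}$, let $g$ be admissible for $\mu$, and let
$\sigma=m_g\mu$. Then
\begin{equation*}
\|\Cau_\sigma\|\leq C_G\qquad\text{and}\qquad
\gamma(\spt\mu)\geq\frac1{C_G}\int m_g\,d\mu,
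\end{equation*}
where $C_G=\exp\big(C(1+\kappa(G))/|G|\big)$ and $C$ is an absolute constant.
\end{thm}

\begin{rem}\label{gap}
Let $G=\T$, let $\mu$ be the area measure $A$ restricted to a compact set $E$,
and let $\ell_E(z,\theta)$ be the length of $E\cap P_\theta^{-1}\{P_\theta z\}$.
Then $g=1/\ell_E$ is admissible, so that
\begin{equation*}
\gamma(E)\geq c\int_E\exp\Big(\frac1\pi\int_\T
\log\frac{1}{\ell_E(z,\theta)}\,d\theta\Big)dAz .
\end{equation*}
If $E$ is the closed $\delta$-neighbourhood $F(\delta)$ of a compact set $F$,
then on the other hand
\begin{equation*}
\Fav(E)=\int_E\int_\T\frac{1}{\ell_E(z,\theta)}\,d\theta\,dAz .
\end{equation*}
Recall that $\gamma(F(\delta))\to\gamma(F)$ as $\delta\to0$, and note that
$\int g\,d\mu\leq|P_\theta(\spt\mu)|$ for every admissible $g$. Thus the
capacity estimate of Theorem \ref{main} for $G=\T$, with the arithmetic mean of
$g$ in place of the geometric mean, is equivalent to the inequality
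$\gamma\geq c\Fav$. In this language \eqref{ct} is an estimate by harmonic
means.
\end{rem}

We shall use two known results on curvature. Let $c(z_1,z_2,z_3)$ be the
reciprocal of the radius of the circle through $z_1,z_2,z_3$, with $c=0$ for
collinear triples, and put $c^2(\nu)=\iiint c^2\,d\nu\,d\nu\,d\nu$. The first
result is the $T(1)$ theorem for the Cauchy transform \cite{NTV,T99}; its
dependence on $a$ follows by applying it to $\nu/a$. The second is due to
Melnikov \cite{Me}. Both are also proved in \cite{Tb}.

\begin{thm}\label{t1}
Let $\nu$ be a finite measure such that $\nu(B(z,r))\leq ar$ for all discs and
$c^2(\nu\lfloor Q)\leq a^2\nu(Q)$ for all squares $Q$. Then
$\|\Cau_\nu\|\leq Ca$.
\end{thm}

\begin{thm}\label{mel}
Let $\nu$ be a measure on a compact set $E$ such that $\nu(B(z,r))\leq r$ for
all discs and $c^2(\nu)\leq\nu(E)$. Then $\gamma(E)\geq c\,\nu(E)$.
\end{thm}

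The idea of the proof of Theorem \ref{main} is that the maps
$z\mapsto z+\lambda\bar z$ join the identity, at $\lambda=0$, holomorphically to
the projections, at $|\lambda|=1$. On the unit circle the Cauchy transform
degenerates to a Hilbert transform on the line plus an integration along the
fibres, and both are controlled by admissibility. We carry this bound to
$\lambda=0$ by interpolation.

The ingredients have precedents. The interpolation scheme is that of Stein
\cite{S} and of Coifman, Cwikel, Rochberg, Sagher and Weiss \cite{CC}. Complex
directions are a standard device for inverting X-ray transforms, see Novikov
\cite{N}. Smooth subdomains of the disc attached to Beurling--Carleson sets
appear in Khrushchev's work \cite{K}. Analytic capacity under holomorphic
motions was studied, with other aims, in \cite{PRY}.

We turn to the consequences. The first bounds analytic capacity from below by
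the entropy of the projections.

\begin{thm}\label{ent}
Let $\mu$ be a probability measure on a compact set $E$ and let
$G\in\mathcal{G}$. Suppose that $P_\theta\mu$ has a density $f_\theta$ for
almost all $\theta\in G$. Then
\begin{equation}\label{enteq}
\gamma(E)\geq\frac1{C_G}
\exp\Big(-\int_G\int_\R f_\theta\log f_\theta\,dt\,d\omega_G\theta\Big).
\end{equation}
In particular, for every $p>1$,
\begin{equation}\label{lp}
\gamma(E)\geq\frac1{C_G}
\Big(\frac{C_0}{|G|}\int_G\|f_\theta\|_p^p\,d\theta\Big)^{-1/(p-1)}.
\end{equation}
\end{thm}

When $p=2$ and $G$ is an interval, \eqref{lp} is \eqref{ct}. In Section 4 we
construct a set to which Theorem \ref{ent} applies although no measure on it
makes the right side of \eqref{ct} positive, for any interval.

For qualitative conclusions one need not integrate with respect to $\mu$. Let
\begin{equation*}
D_\mu(z,\theta)=\limsup_{r\to0}\frac{\mu(\{w:|P_\theta(w-z)|<r\})}{2r}
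\end{equation*}
be the density of $P_\theta\mu$ at $P_\theta z$.

\begin{thm}\label{pv}
Let $\mu$ be a finite measure on a compact set $E$. Let $F$ be the set of
points $z$ such that $\log^+D_\mu(z,\cdot)$ is integrable over some interval,
which may depend on $z$. Then $\mu$ almost all of $F$ is covered by countably
many Borel sets $F_j$ with $\|\Cau_{\mu\lfloor F_j}\|<\infty$. For every finite
complex measure $\nu$ the finite limit
\begin{equation*}
\lim_{\varepsilon\to0}\int_{|z-w|>\varepsilon}\frac{d\nu w}{z-w}
\end{equation*}
exists for $\mu$ almost all $z\in F$. If $\mu(F)>0$, then $\gamma(E)>0$. The
same holds with a fixed set $G\in\mathcal{G}$ in place of the intervals.
\end{thm}

By \cite{T04}, all singular integrals with sufficiently smooth odd kernels of
dimension one are then bounded on $L^2(\mu\lfloor F_j)$. By \cite{MV}, their
truncations converge weakly on the whole of this space.

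Our last theorem requires no integrability and allows an arbitrary set of
directions. For comparison, positive length alone gives only
$\gamma(E(\delta))\geq c(\log(1/\delta))^{-1/2}$, and this rate is attained by
the four corners Cantor set \cite{MTV}.

\begin{thm}\label{sub}
Let $\mu$ be a finite measure on a compact set $E$. Suppose that the set of
$\theta$ for which $P_\theta\mu$ is not singular with respect to Lebesgue
measure has positive measure. Then for every $\varepsilon>0$ there is
$c=c(\mu,\varepsilon)>0$ such that
\begin{equation*}
\gamma(E(\delta))\geq c\,\big(\log(1/\delta)\big)^{-\varepsilon}
\quad\text{for }0<\delta<1/e.
\end{equation*}
\end{thm}

\begin{rem}
Let $E$ be the corner Cantor set whose $k$th generation consists of $4^k$
squares of side $4^{-k}(k+1)^b$, where $0<b<1/2$. It does not have
$\sigma$-finite length, so Besicovitch's projection theorem does not apply. By
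\cite{MTV} and the semiadditivity of $\gamma$, see \cite{Tb}, we have
$\gamma(E(\delta))\leq C(\log(1/\delta))^{b-1/2}$. By \cite{T05} the same holds
for the image of $E$ under any bilipschitz map of the plane. Hence every
measure on any such image has singular projections in almost all directions.
\end{rem}

Below, $c$ and $C$ are positive absolute constants unless stated otherwise, and
$\psi_\delta=(\pi\delta^2)^{-1}\chi_{B(0,\delta)}$. We identify a function
$u\in L^1(\C)$ with the measure $u\,dA$. Thus $P_\theta u$ is the function
$t\mapsto\int u(e^{i\theta}(t+is))\,ds$.

\section{$L^2(\sigma)$ boundedness}

This section contains the proof of Theorem \ref{main}. Put
$L_\lambda z=z+\lambda\bar z$. If $\lambda=re^{2i\theta}$ and
$z=e^{i\theta}(t+is)$, then $t=P_\theta z$ and
\begin{equation}\label{L}
L_\lambda z=e^{i\theta}\big((1+r)t+i(1-r)s\big).
\end{equation}
For $|\lambda|<1$ and compactly supported $u,v\in L^2(\C)$ define
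\begin{equation*}
B_\lambda(u,v)=\iint\frac{u(w)v(z)}{L_\lambda(z-w)}\,dAw\,dAz .
\end{equation*}
As $|L_\lambda z|\geq(1-|\lambda|)|z|$, the integral converges absolutely, and
locally uniformly in $\lambda$. For a bounded function $\rho\geq0$ with compact
support let
\begin{equation*}
N_\lambda(\rho)=\sup\big\{|B_\lambda(f\sqrt\rho,h\sqrt\rho)|:
\|f\|_2\leq1,\ \|h\|_2\leq1\big\}.
\end{equation*}
This is the norm on $L^2(\rho\,dA)$ of the operator with kernel
$1/L_\lambda(z-w)$. It is finite, increasing in $\rho$, and homogeneous of
degree one in $\rho$.

We begin with the behaviour of $B_\lambda$ near the unit circle.

\begin{lm}\label{bdry}
Let $u,v\in L^2(\C)$ vanish outside $B(0,R)$. Then
\begin{equation}\label{unif}
|B_\lambda(u,v)|\leq4\pi R\|u\|_2\|v\|_2\quad\text{for all }|\lambda|<1.
\end{equation}
For every $\theta$ the limit of $B_{re^{2i\theta}}(u,v)$ as $r\uparrow1$
exists, and
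\begin{equation}\label{lim}
\lim_{r\uparrow1}|B_{re^{2i\theta}}(u,v)|
\leq\pi\big\|P_\theta|u|\big\|_2\big\|P_\theta|v|\big\|_2 .
\end{equation}
\end{lm}

\begin{proof}
Write $u_s(t)=u(e^{i\theta}(t+is))$, and define $v_s$ similarly. For real
$a\neq0$ let $H_a$ be convolution on $\R$ with $1/(t+ia)$. Its Fourier
multiplier is
\begin{equation*}
-2\pi i\operatorname{sgn}(a)\,e^{-|a\xi|}\chi_{\{a\xi>0\}}.
\end{equation*}
Hence $\|H_a\|_{L^2\to L^2}\leq2\pi$, and $H_a\to\pi H\mp\pi i$ strongly as
$a\to0\pm$, where $H$ is the Hilbert transform. By \eqref{L}, with
$\eta=(1-r)/(1+r)$,
\begin{equation*}
B_{re^{2i\theta}}(u,v)=\frac{e^{-i\theta}}{1+r}
\iint\Big(\int(H_{\eta(s-s')}u_{s'})\,v_s\,dt\Big)ds\,ds'.
\end{equation*}
The inner integral is at most $2\pi\|u_{s'}\|_2\|v_s\|_2$ in modulus, and
$\int\|u_s\|_2\,ds\leq\sqrt{2R}\,\|u\|_2$. This gives \eqref{unif}. By dominated
convergence the limit as $r\uparrow1$ equals
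\begin{equation*}
\frac{\pi e^{-i\theta}}2\Big(\int(HP_\theta u)\,P_\theta v\,dt
-i\iiint\operatorname{sgn}(s-s')\,u_{s'}(t)v_s(t)\,ds\,ds'\,dt\Big).
\end{equation*}
Each of the two integrals is bounded in modulus by
$\|P_\theta|u|\|_2\|P_\theta|v|\|_2$.
\end{proof}

Inside the disc we compare $N_\lambda$ with $N_0$. Melnikov's identity
\cite{Me} states that for distinct points
\begin{equation*}
c^2(z_1,z_2,z_3)=\sum_{\alpha\in S_3}
\frac{1}{(z_{\alpha(2)}-z_{\alpha(1)})\overline{(z_{\alpha(3)}-z_{\alpha(1)})}}.
\end{equation*}
For bounded compactly supported densities each term is absolutely integrable.
Therefore, whenever $0\leq\rho'\leq\rho$,
\begin{equation}\label{curv}
c^2(\rho')=6\int\Big|\int\frac{\rho'(w)}{z-w}\,dAw\Big|^2\rho'(z)\,dAz
\leq6N_0(\rho)^2\int\rho'\,dA .
\end{equation}

\begin{lm}\label{aff}
Let $\rho\geq0$ be bounded and compactly supported, and suppose that
$\int_{B(z,r)}\rho\,dA\leq2r$ for all discs. Then for $|\lambda|<1$,
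\begin{equation*}
N_\lambda(\rho)\leq C(1-|\lambda|)^{-3}\big(N_0(\rho)+1\big).
\end{equation*}
\end{lm}

\begin{proof}
Let $\nu$ be the image of $\rho\,dA$ under $L_\lambda$. Then $N_\lambda(\rho)$
is the norm of the untruncated Cauchy transform on $L^2(\nu)$. Since $\nu$ has
bounded density, the truncations converge to this operator in norm, and so
$N_\lambda(\rho)\leq\|\Cau_\nu\|$.

The map $L_\lambda$ multiplies distances by at least $1-|\lambda|$ and areas by
$1-|\lambda|^2\leq1$. Hence $\nu(B(z,r))\leq2r/(1-|\lambda|)$. The curvature of
a triple is four times the area of its triangle divided by the product of the
sides. So $L_\lambda$ multiplies it by at most $(1-|\lambda|)^{-3}$. Applying
\eqref{curv} to $\rho'=\rho\chi_{L_\lambda^{-1}Q}$ we get
\begin{equation*}
c^2(\nu\lfloor Q)\leq6(1-|\lambda|)^{-6}N_0(\rho)^2\nu(Q)
\end{equation*}
for every square $Q$. Now use Theorem \ref{t1}.
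\end{proof}

Next we define $\omega_G$. Given $G\in\mathcal{G}$, let $\varphi=0$ on $G$, and
on each complementary interval $(a,b)$ let
\begin{equation*}
\varphi(\theta)=\frac{(\theta-a)^2(b-\theta)^2}{2(b-a)^2}.
\end{equation*}
Then $\dist(\theta,G)^2/8\leq\varphi(\theta)\leq1/3$, and $\varphi'$ is
Lipschitz with an absolute constant. Put
\begin{equation*}
\Omega=\{re^{2i\theta}:0\leq r<1-\varphi(\theta),\ \theta\in\T\},\qquad
\zeta(\theta)=(1-\varphi(\theta))e^{2i\theta}.
\end{equation*}
This is a Jordan domain of class $C^{1,1}$, with absolute bounds, and the rays
from the origin meet its boundary non-tangentially. Let $\omega$ be the
harmonic measure of $\Omega$ at $0$, regarded as a measure on $\T$ by means of
$\zeta$. By the Kellogg--Warschawski theorem, see \cite{P}, Chapter 3, we have
$c\leq d\omega/d\theta\leq C$. We set
\begin{equation*}
\tau=\omega(G),\qquad\omega_G=\tau^{-1}\,\omega\lfloor G .
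\end{equation*}
Then \eqref{om} holds. For $G=\T$ the domain is the unit disc and
$\omega_\T=d\theta/\pi$. Moreover,
\begin{equation}\label{bc}
\tau\geq c|G|\qquad\text{and}\qquad
\int_{\T\setminus G}\log\frac1\varphi\,d\omega\leq C(1+\kappa(G)).
\end{equation}

The following lemma is the main step. On $G$ we interpolate with the weights
$g(\cdot,\theta)$. On the rest of $\partial\Omega$ we use the weight $m_g$
itself, and absorb the resulting power of the unknown norm.

\begin{lm}\label{key}
Let $G\in\mathcal{G}$ and let $g:\C\times G\to[0,\infty)$ be a bounded Borel
function which vanishes for $z\notin B=B(0,R)$. Suppose that
$P_\theta g(\cdot,\theta)\leq1$ almost everywhere, for almost all
$\theta\in G$. Then
\begin{equation*}
N_0(m_g)\leq\exp\big(C(1+\kappa(G))/|G|\big).
\end{equation*}
\end{lm}

\begin{proof}
For $\eta>0$ the function $(g+\eta\chi_B)/(1+2R\eta)$ satisfies the same
hypotheses, and its geometric mean is at least $m_g/(1+2R\eta)$. We may
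therefore assume that $\log g$ is bounded on $B\times G$.

Write $\rho=m_g$ and $N=N_0(\rho)<\infty$. We may assume that $N\geq1$. By
Jensen's inequality and the hypothesis,
\begin{equation*}
\int_{B(z,r)}\rho\,dA\leq\int_G\int_{B(z,r)}g(\cdot,\theta)\,dA\,d\omega_G\theta
\leq2r,
\end{equation*}
so Lemma \ref{aff} applies to $\rho$. For $z\in B$ define
\begin{equation*}
b(z,\theta)=\begin{cases}
\log g(z,\theta),&\theta\in G,\\
\log\rho(z),&\theta\in\T\setminus G.
\end{cases}
\end{equation*}
This function is bounded, and
\begin{equation*}
\int_\T b(z,\theta)\,d\omega\theta=\tau\log\rho(z)+(1-\tau)\log\rho(z)=\log\rho(z).
\end{equation*}
Let $\Psi$ be a conformal map of $\Omega$ onto the unit disc with $\Psi(0)=0$,
extended to the boundary. For $z\in B$ and $\lambda\in\Omega$ put
\begin{equation*}
W_\lambda(z)=\exp\Big(\frac12\int_\T
\frac{\Psi(\zeta(\theta))+\Psi(\lambda)}{\Psi(\zeta(\theta))-\Psi(\lambda)}
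\,b(z,\theta)\,d\omega\theta\Big).
\end{equation*}
Then $W$ is bounded on $B\times\Omega$, it is holomorphic in $\lambda$, and
$W_0=\sqrt\rho$. By the theorems of Fatou and Fubini, for almost every $\theta$
the functions $W_\lambda$ converge almost everywhere in $B$ as
$\lambda\to\zeta(\theta)$ along the ray. The limit $W^\theta$ satisfies
$|W^\theta(z)|^2=e^{b(z,\theta)}$.

Fix $f,h\in L^2(\C)$ of norm at most one which vanish outside $B$, and let
\begin{equation*}
\Phi(\lambda)=B_\lambda(fW_\lambda,hW_\lambda),\qquad\lambda\in\Omega .
\end{equation*}
This function is holomorphic, and by \eqref{unif} it is bounded. Its radial
limits $\Phi^*(\theta)$ thus satisfy
\begin{equation}\label{jen}
\log|\Phi(0)|\leq\int_\T\log|\Phi^*(\theta)|\,d\omega\theta .
\end{equation}
For almost every $\theta$ we have $fW_\lambda\to fW^\theta$ and
$hW_\lambda\to hW^\theta$ in $L^2$ along the ray. By \eqref{unif} again,
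$\Phi^*(\theta)$ is the radial limit of $B_\lambda(fW^\theta,hW^\theta)$.

Suppose first that $\theta\in G$. The Cauchy--Schwarz inequality on each fibre
gives
\begin{equation*}
\big(P_\theta|fW^\theta|\big)^2\leq P_\theta(|f|^2)\,P_\theta g(\cdot,\theta)
\leq P_\theta(|f|^2).
\end{equation*}
Hence $\|P_\theta|fW^\theta|\|_2\leq1$, and the same holds for $h$. By
\eqref{lim},
\begin{equation*}
|\Phi^*(\theta)|\leq\pi\quad\text{for almost all }\theta\in G .
\end{equation*}
If instead $\theta\notin G$, then $|\zeta(\theta)|=1-\varphi(\theta)<1$ and
$|W^\theta|=\sqrt\rho$. By Lemma \ref{aff},
\begin{equation*}
|\Phi^*(\theta)|\leq N_{\zeta(\theta)}(\rho)\leq C\varphi(\theta)^{-3}N
\quad\text{for almost all }\theta\notin G .
\end{equation*}
We insert these two bounds in \eqref{jen} and take the supremum over $f$ and
$h$. Using \eqref{bc} we obtain
\begin{equation*}
\log N\leq\tau\log\pi+(1-\tau)\log N+C(1+\kappa(G)).
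\end{equation*}
Since $N$ is finite and $\tau\geq c|G|$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After changing $g$ on a null set of directions we may assume that the
admissibility condition holds for all $\theta\in G$. As in the preceding proof,
Jensen's inequality gives
\begin{equation}\label{gr}
\sigma(B(z,r))\leq2r\quad\text{for all discs}.
\end{equation}
For $\delta>0$ let
\begin{equation*}
g_\delta(z,\theta)=\int\psi_\delta(z-w)\,g(w,\theta)\,d\mu w .
\end{equation*}
This function is bounded by $\|\psi_\delta\|_\infty\diam(\spt\mu)$ and has
bounded support. Its projection $P_\theta g_\delta(\cdot,\theta)$ is the
convolution of $P_\theta(g(\cdot,\theta)\mu)$ with a probability density, and
so it is at most $1$. By Lemma \ref{key}, $N_0(m_{g_\delta})\leq M$, where
$M=\exp(C(1+\kappa(G))/|G|)\geq1$.

We claim that
\begin{equation}\label{hol}
\sigma*\psi_\delta\leq m_{g_\delta}.
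\end{equation}
Fix $z$ and $\eta>0$, and write $a(\theta)=g_\delta(z,\theta)+\eta$. By
Jensen's inequality,
\begin{equation*}
m_g(w)\leq\exp\Big(\int_G\log a\,d\omega_G\Big)
\int_G\frac{g(w,\theta)}{a(\theta)}\,d\omega_G\theta .
\end{equation*}
Integration against $\psi_\delta(z-w)\,d\mu w$ gives
$\sigma*\psi_\delta(z)\leq\exp\int\log a\,d\omega_G$. Letting $\eta\to0$ we get
\eqref{hol}.

Now let $S$ be any Borel set. By \eqref{hol} and \eqref{curv},
\begin{equation*}
c^2\big((\sigma\lfloor S)*\psi_\delta\big)\leq6M^2\sigma(S).
\end{equation*}
The function $c(z_1,z_2,z_3)$ is lower semicontinuous on $\C^3$. Letting
$\delta\to0$ and using Fatou's lemma, we conclude that
\begin{equation*}
c^2(\sigma\lfloor S)\leq6M^2\sigma(S).
\end{equation*}
Together with \eqref{gr} and Theorem \ref{t1}, this yields
$\|\Cau_\sigma\|\leq CM$. Finally, the measure $\sigma/(3M)$ satisfies the
hypotheses of Theorem \ref{mel}, whence
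$\gamma(\spt\mu)\geq c\,\sigma(\C)/M$. As $|G|\leq\pi$, the absolute factors
can be absorbed in $C_G$.
\end{proof}

\section{Entropy, principal values and non-singular projections}

We use the following standard facts from the differentiation theory of
measures. For each $\theta$, the function $D_\mu(z,\theta)$ is positive for
$\mu$ almost all $z$. The image under $P_\theta$ of the restriction of $\mu$ to
$\{z:D_\mu(z,\theta)<\infty\}$ is the absolutely continuous part of
$P_\theta\mu$, and its density at $P_\theta z$ is $D_\mu(z,\theta)$. It follows
that the Borel function
\begin{equation}\label{can}
g(z,\theta)=\begin{cases}
1/D_\mu(z,\theta),&0<D_\mu(z,\theta)<\infty,\\
0,&\text{otherwise},
\end{cases}
\end{equation}
is admissible for $\mu$, for every $G\in\mathcal{G}$.

\begin{proof}[Proof of Theorem \ref{ent}]
For almost all $\theta\in G$,
\begin{equation*}
\int\log D_\mu(z,\theta)\,d\mu z=\int f_\theta\log f_\theta\,dt .
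\end{equation*}
The negative part of the integrand contributes at most $\diam(E)/e$, so
Fubini's theorem applies. With $g$ as in \eqref{can}, Jensen's inequality gives
\begin{equation*}
\int m_g\,d\mu\geq
\exp\Big(-\iint\log D_\mu(z,\theta)\,d\mu z\,d\omega_G\theta\Big).
\end{equation*}
Thus \eqref{enteq} follows from Theorem \ref{main}. By Jensen's inequality once
more,
\begin{equation*}
(p-1)\iint\log D_\mu\,d\mu\,d\omega_G
\leq\log\iint D_\mu^{p-1}\,d\mu\,d\omega_G
=\log\int_G\|f_\theta\|_p^p\,d\omega_G\theta .
\end{equation*}
This and \eqref{om} give \eqref{lp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pv}]
It suffices to consider closed intervals with rational endpoints. There are
countably many of them, so we may fix $G\in\mathcal{G}$ and let $F$ be the set
where $\log^+D_\mu(z,\cdot)$ is integrable over $G$. Take $g$ as in
\eqref{can}. By \eqref{om}, $m_g>0$ at $\mu$ almost all points of $F$.

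Let $F_j=\{z\in F:m_g(z)\geq1/j\}$. Then $\mu\lfloor F_j\leq j\sigma$, where
$\sigma=m_g\mu$, and Theorem \ref{main} gives
$\|\Cau_{\mu\lfloor F_j}\|\leq jC_G$. It also gives $\gamma(E)>0$ if
$\mu(F)>0$. By \eqref{gr}, $\mu\lfloor F_j$ has linear growth. A theorem of
Tolsa \cite{T98} says that if a measure has linear growth and $L^2$ bounded
Cauchy transform, then the principal values of the Cauchy transform of any
finite complex measure exist almost everywhere with respect to it. This proves
the remaining assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
We may assume that $\mu$ is a probability measure. Let
\begin{equation*}
M(z,\theta)=\sup_{r>0}\frac{\mu(\{w:|P_\theta(w-z)|<r\})}{2r}.
\end{equation*}
This is finite whenever $D_\mu(z,\theta)$ is. By the hypothesis there is thus
$K\geq1$ such that $\{M\leq K\}$ has positive $\mu\times d\theta$ measure.

Fix $0<\eta<1$. Apply the Lebesgue density theorem in $\theta$ for each $z$,
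using intervals with rational endpoints. We find a closed interval $I$ and a
compact set $F\subset E$ with $\mu(F)>0$ such that
\begin{equation}\label{den}
|\{\theta\in I:M(z,\theta)>K\}|\leq\eta|I|\quad\text{for all }z\in F .
\end{equation}
Put $\mu_0=\mu(F)^{-1}\mu\lfloor F$ and $K_0=K/\mu(F)$. Every $z\in F$ has a
direction with $M(z,\theta)\leq K$, and hence $\mu_0(B(z,r))\leq2K_0r$ for
$z\in F$ and $r>0$.

Let $0<\delta<1/e$ and $\Lambda=\log(1/\delta)>1$. The probability measure
$\mu_0*\psi_\delta$ is supported in $E(\delta)$. Denote the density of its
projection by $f_\theta$. Since $P_\theta\psi_\delta\leq\delta^{-1}
\chi_{[-\delta,\delta]}$, we have for $z\in F$ and $|u|<\delta$,
\begin{equation*}
f_\theta(P_\theta(z+u))\leq Y(z,\theta):=
\delta^{-1}\mu_0(\{w:|P_\theta(w-z)|<2\delta\}).
\end{equation*}
If $M(z,\theta)\leq K$, then $Y(z,\theta)\leq4K_0$. Moreover,
\begin{equation*}
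\int_\T Y(z,\theta)\,d\theta\leq C\int\frac{d\mu_0w}{\delta+|z-w|}
\leq CK_0\Lambda .
\end{equation*}
On the exceptional set in \eqref{den} we use the inequality
$\log^+Y\leq\log\Lambda+Y/\Lambda$. By \eqref{om} that set has $\omega_I$
measure at most $C_0\eta$. Therefore, for $z\in F$,
\begin{equation*}
\int_I\log^+Y(z,\theta)\,d\omega_I\theta
\leq\log(4K_0)+C_0\eta\log\Lambda+CK_0/|I| .
\end{equation*}
Since $\int f_\theta\log f_\theta\,dt\leq\int\log^+Y(z,\theta)\,d\mu_0z$,
inequality \eqref{enteq} with $G=I$ gives
\begin{equation*}
\gamma(E(\delta))\geq c(I,K_0)\,\Lambda^{-C_0\eta}.
\end{equation*}
The constant $C_0$ does not depend on $I$, so it remains to choose
$\eta\leq\varepsilon/C_0$.
\end{proof}

\section{A set without square integrable projections}

We check that Theorem \ref{ent} goes beyond \eqref{ct} as a criterion for sets,
and not only for measures. We write $\|P_\theta\nu\|_2=\infty$ if
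$P_\theta\nu$ has no density in $L^2$.

\begin{thm}
There is a compact set $E$ with the following properties.
\begin{enumerate}
\item It carries a probability measure $\mu$ with
$\int_\T\|P_\theta\mu\|_2\,d\theta<\infty$.
\item $\int_I\|P_\theta\nu\|_2^2\,d\theta=\infty$ for every probability measure
$\nu$ on $E$ and every interval $I$.
\end{enumerate}
\end{thm}

A probability density $f$ satisfies $\|f\|_{3/2}^{3/2}\leq\|f\|_2$. So by (1),
the estimate \eqref{lp} with $p=3/2$ gives $\gamma(E)>0$.

\begin{proof}
Let $(\alpha_k)_{k\geq1}$ be dense in $\T$. We construct decreasing compact
sets $E_k$, and bounded probability densities $\rho_k$ supported in the
interior of $E_k$. Start with $E_0=\overline{B}(0,2)$ and $\rho_0=\psi_1$.

Given $\rho_{k-1}$, choose $n$ independent random points with this density. At
each of them centre a segment of length $4^k/n$ and direction $ie^{i\alpha_k}$,
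and spread the mass $1/n$ uniformly on it. Call the resulting measure $\nu_k$.
We take $n$ so large that $\spt\nu_k$ lies in the interior of $E_{k-1}$. In the
expansion of $\|P_\theta\nu_k\|_2^2$, the pairs of distinct segments contribute
at most $\|P_\theta\rho_{k-1}\|_2^2$ in expectation. The diagonal terms add up
to $4^{-k}|\sin(\theta-\alpha_k)|^{-1}$. Hence
\begin{equation*}
\mathbb{E}\|P_\theta\nu_k\|_2\leq\|P_\theta\rho_{k-1}\|_2
+2^{-k}|\sin(\theta-\alpha_k)|^{-1/2},
\end{equation*}
and we can fix the points so that
\begin{equation}\label{ex1}
\int_\T\|P_\theta\nu_k\|_2\,d\theta
\leq\int_\T\|P_\theta\rho_{k-1}\|_2\,d\theta+C2^{-k}.
\end{equation}
Let $E_k$ be the closed $\delta_k$-neighbourhood of $\spt\nu_k$, and let
$\rho_k=\nu_k*\psi_{\delta_k/2}$. Then
$|P_\theta E_k|\leq4^k|\theta-\alpha_k|+2n\delta_k$. We choose $\delta_k$ so
small that $E_k\subset E_{k-1}$ and
\begin{equation}\label{ex2}
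\int_{|\theta-\alpha_k|<1/k}\frac{d\theta}{|P_\theta E_k|}\geq k .
\end{equation}

Let $E=\bigcap_kE_k$, and let $\mu$ be a weak limit of a subsequence of the
$\rho_k$. Convolution with a probability measure does not increase the $L^2$
norms of the projections. So (1) follows from \eqref{ex1}, lower semicontinuity
and Fatou's lemma. If $\nu$ is a probability measure on $E$, then
$\|P_\theta\nu\|_2^2\geq1/|P_\theta E_k|$ by the Cauchy--Schwarz inequality.
Every interval contains $(\alpha_k-1/k,\alpha_k+1/k)$ for infinitely many $k$,
and therefore (2) follows from \eqref{ex2}.
\end{proof}

\end{document}
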